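\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{construction}{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\conv}{conv}

\title{The number of triangulated spheres in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be the number of facets of the cyclic $(d+1)$-polytope with $n$ vertices. The Upper Bound Theorem implies that the $d$-sphere has at most $2^{O(dF\log n)}$ triangulations with $n$ vertices. Here we show that the true number is $2^{(2+o(1))F/d}$ whenever $d\to\infty$, $n/d\to\infty$ and $n\le 2^{2^{d/33}}$. The upper bound holds for all triangulations, shellable or not, PL or not. The lower bound comes from two constructions, one for each parity of $d$.

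It follows that in this range almost all spheres have $(1-o(1))F$ facets. We also show that the number of $n$-vertex spheres of all dimensions together is $2^{\Theta(\phi^n n^{-3/2})}$, where $\phi$ is the golden ratio.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $s_d(n)$ be the number of combinatorially distinct triangulations of the $d$-sphere with $n$ vertices. By Stanley's Upper Bound Theorem~\cite{Stanley} none of them has more facets than the cyclic $(d+1)$-polytope, which has
\begin{equation}\label{eq:F}
F=F_d(n)=
\begin{cases}
\frac{n}{n-k}\binom{n-k}{k} & \text{if } d=2k-1,\\[3pt]
2\binom{n-k}{k-1} & \text{if } d=2k-2.
\end{cases}
\end{equation}
Kalai~\cite{Kalai} deduced that $\log s_d(n)\le (d+1)F\log n$. (Logarithms are in base two.) For fixed $d\ge 3$, a lower bound of the order of $F$ was found by Kalai for even $d$, and by Nevo, Santos and Wilson~\cite{NSW} for odd $d$, after work of Pfeifle and Ziegler~\cite{PZ}.

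The two bounds differ by a factor $\log n$, and also by a factor depending on $d$. For $d=2k-1$ the lower bound in~\cite{NSW} is of order $n^k/k^{k+1}$ while $F\sim n^k/k!$, so this second factor is exponential in $d$. The $\log n$ is known to disappear for spheres that can be built one facet at a time, such as shellable or locally constructible ones (Benedetti and Ziegler~\cite{BZ}, Yang~\cite{Yang}). For arbitrary spheres, Kalai's has remained the best upper bound; see~\cite{NZ}.

Our main result removes both factors, and gives an asymptotic formula for $\log s_d(n)$, as soon as the dimension is at least a constant times $\log\log n$.

\begin{theorem}\label{t:main}
For every $\eta>0$ there is a $C$ such that, if $d\ge C$ and $Cd\le n\le 2^{2^{d/33}}$, then
\[
(2-\eta)\frac{F_d(n)}{d}\ \le\ \log s_d(n)\ \le\ (2+\eta)\frac{F_d(n)}{d}.
\]
\end{theorem}

The constant has a simple meaning. A bistellar flip in the middle dimension involves about $d/2$ facets, so a sphere has room for about $2F/d$ disjoint ones. The theorem says that some sphere has that many independent flips, and that flipping them accounts, on the logarithmic scale, for all spheres. In this respect it resembles Kleitman's solution of Dedekind's problem~\cite{Kleitman}, where the subsets of a single largest antichain account for all antichains.

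Theorem~\ref{t:main} combines the following two statements, in which $n$ has no upper limit.

\begin{theorem}[Section~\ref{sec:holes}]\label{t:upper}
Let $\eta>0$, let $d$ be large in terms of $\eta$, and let $n\ge 1.6\,d$. For every $N$, the logarithm of the number of homology $d$-spheres with vertices in $\{1,\dots,n\}$ and at most $N$ facets is at most
\[
\frac{2N+\eta F}{d}+2^{-d/32}F\log n .
\]
\end{theorem}

\begin{theorem}[Theorems~\ref{thm:even} and~\ref{thm:odd}]\label{t:lower}
For every $d\ge 3$ and $n\ge d+4$,
\[
\log s_d(n)\ \ge\ \Big(1-\frac{d+3}{n}\Big)^3\frac{2F}{d+3}-\log n!\,.
\]
\end{theorem}

For $d=2k-1$ fixed the right-hand side is asymptotic to $n^k/(k+1)!$, which improves on~\cite{NSW} for every $k\ge2$.

The difficulty in Theorem~\ref{t:upper} is that a general sphere has no order of its facets along which it can be rebuilt. The proof goes as follows:
\begin{itemize}
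\item Record a very small sample of the facets. By the hard Lefschetz theorem, the sample confines all the other facets to a list of $2^{O(\log^2 d)}F$ candidates (Section~\ref{sec:candidates}).
\item Order the vertices at random, and reveal the facets according to their lowest vertices. In each step we know the link of a face, except for a sparse random set of holes.
\item Show that almost every hole is either determined by its boundary, or is a free sum of two simplices of nearly equal dimensions. The latter can be filled in two ways.
\item Show that the correct filling can be guessed from the surroundings, with few errors, in all but about $2N/d$ of these holes.
\end{itemize}
The first step follows the pattern of the container method~\cite{BMS,ST}. The use of a random order in the second is borrowed from entropy proofs such as Radhakrishnan's~\cite{Radha}.

We mention three consequences. The first describes a typical sphere.

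\begin{corollary}\label{c:typical}
Let $d\to\infty$ and $n/d\to\infty$, with $n\le 2^{2^{d/33}}$. Then almost all $d$-spheres with $n$ vertices have $(1-o(1))F_d(n)$ facets.
\end{corollary}

Kalai conjectured that, for fixed $d$, the logarithm of the number of neighborly $d$-spheres is asymptotic to $\log s_d(n)$; see~\cite{Kalai,NZ}. Nevo, Santos and Wilson asked whether the corresponding ratio for geodesic spheres (those realizable as complete simplicial fans) has a positive limit. When $d$ is even and grows with $n$, both ratios tend to one.

\begin{corollary}\label{c:neighborly}
In the range of Corollary~\ref{c:typical} and for even $d$, there are $s_d(n)^{1-o(1)}$ spheres of dimension $d$ with $n$ vertices that are both neighborly and geodesic.
\end{corollary}

Kalai~\cite{Kalai} also considered the number $s(n)$ of $n$-vertex spheres of all dimensions, and proved that $\log s(n)=\phi^{(1+o(1))n}$, where $\phi=(1+\sqrt5)/2$. We obtain the order of magnitude.

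\begin{corollary}\label{c:total}
$\log s(n)=\Theta(\phi^n n^{-3/2})$.
\end{corollary}

We do not decide whether the factor $\log n$ is needed when $d$ is fixed and $n\to\infty$. In that regime Theorem~\ref{t:upper} only makes its coefficient exponentially small in $d$. The factor would disappear if the number of $d$-spheres were at most exponential in the number of facets, which is a well-known open problem~\cite{Gromov,DP}.

\section{Preliminaries}\label{sec:prelim}

We refer to~\cite{Ziegler} for polytopes and to~\cite{DRS} for triangulations and flips. Faces are identified with their vertex sets, and we write $G+v$ and $G-v$ for $G\cup\{v\}$ and $G\sm\{v\}$. Throughout, $D=d+1$ is the number of vertices in a facet, $F=F_d(n)$ and $[n]=\{1,\dots,n\}$. A \emph{ridge} is a face with one vertex less than a facet. Two facets are \emph{adjacent} if they share a ridge. The \emph{degree} $\deg\tau$ of a face is the number of facets containing it.

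A \emph{homology sphere} is a pure simplicial complex in which the link of every face, including the empty one, has the $\Z/2$-homology of a sphere of its dimension. Triangulated spheres and their links are homology spheres, and homology spheres of dimension at most two are spheres. In a homology sphere each ridge has degree two and any two facets are joined by a chain of adjacent ones. In particular, a subcomplex that is a sphere of the same dimension is the whole complex.

\begin{lemma}\label{l:faces}
Let $d\ge 25$, $n\ge 1.6\,d$ and $r\le D/4$. A homology $d$-sphere with at most $n$ vertices has at most $9\cdot 2^{-r}\binom Dr F$ faces with $D-r$ vertices.
\end{lemma}

\begin{proof}
By the Dehn--Sommerville relations this number of faces is $\sum_j \binom jr h_j$. The Upper Bound Theorem~\cite{Stanley} says that $h_j\le h_j^*:=\binom{n-D+i-1}{i}$, where $i=\min(j,D-j)$, and $\sum_j h^*_j=F$. For $i\le D/2$ we have $h^*_{i-1}/h^*_i=i/(n-D+i-1)\le 1/2$. Hence $h_j\le 2^{-l}F$ for $j=\lceil D/2\rceil+l$ and $l\ge0$. For these $j$,
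\[
\binom jr\le \binom Dr\Big(\frac jD\Big)^r\le 2^{-r}\binom Dr e^{(j-D/2)/2}\le 2^{-r}\binom Dr e^{1/4+l/2}.
\]
For $j<D/2$ we have $\binom jr\le 2^{-r}\binom Dr$. Finally, $1+e^{1/4}/(1-\sqrt e/2)<9$.
\end{proof}

We use the hard Lefschetz theorem for spheres, due to Adiprasito~\cite{Adiprasito} and to Papadakis and Petrotou~\cite{PP}, in the form given by~\cite[Theorem 1.2]{KX}.

\begin{theorem}\label{t:HL}
Let $L$ be a homology sphere whose facets have $j$ vertices. There are a field $\Bbbk$ of characteristic two and linear forms $\theta_1,\dots,\theta_j,\omega$ in the Stanley--Reisner ring $\Bbbk[L]$ such that, in $A=\Bbbk[L]/(\theta_1,\dots,\theta_j)$, multiplication by $\omega^{j-2i}$ is an isomorphism $A_i\to A_{j-i}$ for all $i\le j/2$.
\end{theorem}

For the constructions we realize cyclic polytopes on the curve
\[
\gamma(\theta)=(\cos\theta,\sin\theta,\dots,\cos(k-1)\theta,\sin(k-1)\theta)\in\R^{2k-2},\qquad k\ge2.
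\]
Any $2k-1$ points on it are affinely independent. A set $G$ of $2k$ points on it is a circuit, whose Radon partition consists of the two alternating $k$-subsets $y$ and $y'$. So $\conv(G)$ has two triangulations, $\{G-v:v\in y'\}$ and $\{G-v:v\in y\}$. If a triangulation of a point set contains the first, substituting the second for it is a \emph{flip}. The faces that disappear are those containing $y$, and the ones that appear are those containing $y'$. We say that the flip \emph{destroys} $y$ and \emph{creates} $y'$.

\section{Few candidates for the facets}\label{sec:candidates}

In this section and the next, $d$ is large and $n\ge 1.6\,d$. All asymptotic notation is uniform in $n$.

Our first lemma is a crude form of the Gr\"unbaum--Kalai--Sarkaria inequality, which was derived from the Lefschetz property in~\cite{Adiprasito}.

\begin{lemma}\label{l:sparse}
Let $L$ be a homology sphere whose facets have $j$ vertices, and let $m\ge 2$ with $j/2<m\le j$. One can choose a vertex $v(e)\in e$ in each face $e$ of size $m$ so that no set is of the form $e-v(e)$ for more than $2^{3j}$ faces $e$.
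\end{lemma}

\begin{proof}
Let $E$ be any family of faces of size $m$. Let $\Gamma$ be the complex it generates and $E'$ the set of faces of $\Gamma$ of size $m-1$. By Theorem~\ref{t:HL} the forms $\theta_1,\dots,\theta_j,\omega$ generate an ideal containing $\Bbbk[L]_m$, and the same then holds in the quotient $\Bbbk[\Gamma]$. Every non-zero monomial of degree $m-1$ in $\Bbbk[\Gamma]$ is supported in a member of $E'$, so
\[
|E|\le \dim\Bbbk[\Gamma]_m\le (j+1)\dim\Bbbk[\Gamma]_{m-1}\le (j+1)\binom{2m-3}{m-1}|E'|\le 2^{3j}|E'|.
\]
Now apply Hall's theorem.
\end{proof}

This implies that few sets can have almost all of their $m$-subsets in $L$.

\begin{lemma}\label{l:complete}
Let $r\ge1$, $m\ge r+1$, $s\ge 0$ and $j\ge m+r$. Let $L$ be a homology sphere whose facets have $m+r$ vertices, with $f$ faces of size $m$. Call a set of size $m+s$ \emph{almost complete} if fewer than $\binom{m-r-1+s}{s}$ of its $m$-subsets are non-faces of $L$. Then there are at most $2^{5j(m+s)}f$ almost complete sets.
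\end{lemma}

\begin{proof}
We fix $r$ and $j$ and use induction on $m+s$. For $s=0$ the almost complete sets are the faces. Let $s\ge1$ and let $A$ be almost complete. It contains a face $e$ of size $m$. Let $v=v(e)$ be as in Lemma~\ref{l:sparse}. By Pascal's rule, one of the following holds:
\begin{itemize}
\item Fewer than $\binom{m-r-2+s}{s}$ of the non-faces of size $m$ in $A$ contain $v$. This forces $m\ge r+2$, and says that $A-v$ is almost complete in $\lk v$, with parameters $(m-1,s)$. Summing over $v$, there are at most $2^{5j(m+s-1)}mf$ such sets $A$.
\item Fewer than $\binom{m-r-2+s}{s-1}$ of them avoid $v$. Then $A-v$ is almost complete in $L$, with parameters $(m,s-1)$. We recover $A$ from $A-v$ by choosing the subset $e-v$ and then $e$, in at most $2^{m+s}2^{3j}$ ways.
\end{itemize}
We only need, and only claim, the case $s\le r$, in which $m+s\le j$. The statement then follows from $m+2^{4j}\le 2^{5j}$.
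\end{proof}

For a family $S$ of $D$-subsets of $[n]$, say that a set is \emph{covered} if it lies in a member of $S$. Let $H_r(S)$ be the family of $D$-subsets of $[n]$ in which the proportion of uncovered $(D-r)$-subsets is less than $(4/5)^r$.

\begin{lemma}\label{l:sample}
Let $K$ be a homology $d$-sphere with vertices in $[n]$, and let $1\le r\le D/10$. There is a set $S$ of at most $10(4/5)^rF$ facets of $K$ such that $H_r(S)$ contains every facet of $K$ and
\[
|H_r(S)|\le 9\cdot 2^{500r^2}D^{10r}F .
\]
\end{lemma}

\begin{proof}
Select each facet independently with probability $\rho=(4/5)^r$. Since $x(1-\rho)^x\le1/\rho$ for all $x\ge 0$, Lemma~\ref{l:faces} shows that the expected number of pairs formed by a facet and an uncovered $(D-r)$-subset of it is at most $9(5/8)^r\binom DrF$. Hence the expected number of facets in which a proportion $\rho$ or more of these subsets is uncovered is at most $9(25/32)^rF\le 9\rho F$. Adding these facets to the selected ones gives, for some outcome, a set $S$ with $|S|\le10\rho F$ and with all facets in $H_r(S)$.

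Now let $G\in H_r(S)$. By averaging, there is a set $A\subseteq G$ of size $10r$ such that $G\sm R$ is uncovered for less than a proportion $\rho$ of the $r$-subsets $R\subseteq A$. In particular, $\sigma=G\sm A$ is a face of $K$. Since $\rho\binom{10r}{r}\le\binom{9r-1}{r}$, the set $A$ is almost complete in $\lk\sigma$, with $m=9r$ and $s=r$. We apply Lemma~\ref{l:complete} with $j=10r$ and sum over $\sigma$. Each face of $K$ of size $D-r$ is counted $\binom{D-r}{9r}\le D^{9r}$ times, and Lemma~\ref{l:faces} gives the bound.
\end{proof}

\begin{theorem}\label{t:candidates}
There is a collection $\mathcal H$ of families of $D$-subsets of $[n]$ such that:
\begin{enumerate}
\item The facets of each homology $d$-sphere with vertices in $[n]$ all lie in one $H\in\mathcal H$.
\item Every $H\in \mathcal H$ has $|H|\le 2^bF$, where $b=O(\log^2D)$.
\item $\log|\mathcal H|\le 2^{-d/32}F\log n+O(F/D^2)$.
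\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{l:sample} to each sphere twice, with $r_1=\lfloor D/10\rfloor$ and with $r_2=\lceil 13\log D\rceil$. This gives sets $S_1$ and $S_2$, and we let $\mathcal H$ consist of all the families $H_{r_2}(S_2)$ so obtained. Parts (1) and (2) are immediate.

The logarithm of the number of choices for $S_1$ is at most $10(4/5)^{r_1}FD\log n$. For large $d$ this is less than $2^{-d/32}F\log n$, because $(4/5)^{1/10}<2^{-1/32}$. Once $S_1$ is given, $S_2$ consists of at most $F/D^4$ members of $H_{r_1}(S_1)$, which has size $2^{O(D^2)}F$. This leaves $2^{O(F/D^2)}$ choices.
\end{proof}

\section{Erasing and filling holes in links}\label{sec:holes}

Here we prove Theorem~\ref{t:upper}. We may assume $N\le F$. Fix a small $\delta>0$, let $D$ be large in terms of $\delta$, and put
\[
\eps=\delta^4,\qquad t=\lceil\log^2D\rceil,\qquad M=\binom Dt F .
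\]
Let $K$ be a homology $d$-sphere with vertices in $[n]$ and at most $N$ facets. By a \emph{$t$-link} we mean the link $L$ of a face of $K$ with $D-t$ vertices. Its facets have $t$ vertices, and we denote their number by $|L|$. Then $\sum_L|L|\le\binom DtN\le M$. More generally, for $r\le t$,
\begin{equation}\label{eq:harmonic}
\sum_L\ \sum_{G\text{ facet of }L}\ \sum_{R\subseteq G,\ |R|=r}\frac1{\deg_L(G\sm R)}\ \le\ 9\cdot2^{-r}\binom tr M .
\end{equation}
Indeed, the left-hand side counts each face of $K$ of size $D-r$ exactly $\binom{D-r}{t-r}$ times, so this is Lemma~\ref{l:faces}.

\subsection{Pockets}

\begin{definition}
A \emph{pocket} of a $t$-link $L$ is a set $W$ of $t+1$ vertices containing at least two facets. Its two \emph{sides} are
\[
S=\{a\in W: W-a\text{ is a facet}\}\qquad\text{and}\qquad T=W\sm S.
\]
The pocket is \emph{large} if $|S|\ge(\frac12-\eps)t$, \emph{oversized} if $|S|>(\frac12+\eps)t$, and \emph{balanced} if both $|S|$ and $|T|$ are at most $(\frac12+\eps)t$.
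\end{definition}

The facets in a pocket are pairwise adjacent, and two pockets share at most one facet. Since a facet has $t$ neighbors, it lies in at most two large pockets. We call it \emph{double} if it lies in two. Both sides of a balanced pocket have size at least $(\frac12-\eps)t+1$, so balanced pockets are large.

The \emph{boundary ridges} of a pocket are the sets $W-a-b$ with $a\in S$ and $b\in T$. Each lies in the facet $W-a$ and in an \emph{outer facet} $W-a-b+u(a,b)$, where $u(a,b)\notin W$. We regard $u$ as a matrix, with rows $S$ and columns $T$. A row or column is \emph{heavy} if some value occurs in it at least $(\frac12-\eps)t-1$ times. In a balanced pocket, at most $3\eps t$ entries of a heavy row or column differ from this \emph{dominant} value.

\begin{definition}
A balanced pocket is:
\begin{enumerate}
\item \emph{quiet} if fewer than $\delta t^2$ of its boundary ridges have an outer facet that lies in two balanced pockets;
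\item \emph{misleading} if at least $\delta t^2$ of its boundary ridges have a double outer facet, and it has no more heavy rows than heavy columns.
\end{enumerate}
\end{definition}

The trivial bound for the number of balanced pockets in $L$ is about $4|L|/t$. Parts (3) and (4) below are what allows us to replace this $4$ by a $2$.

\begin{lemma}\label{l:pockets}
In all the $t$-links together there are at most:
\begin{enumerate}
\item $M/D^2$ facets lying in oversized pockets;
\item $5M/t$ balanced pockets;
\item $\binom DtN\big/\big((\frac12-\sqrt\delta)t\big)$ quiet pockets;
\item $20\delta^3M/t$ misleading pockets.
\end{enumerate}
\end{lemma}

\begin{proof}
For part (1), let $r=\lfloor\eps t/2\rfloor$ and let $G=W-a$ be a facet in an oversized pocket. For each $r$-subset $R\subseteq S-a$, the link of $G\sm R$ is the boundary of the simplex $R+a$, so $\deg(G\sm R)=r+1$. The number of these $R$ is
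\[
\binom{|S|-1}{r}\ge\Big(\frac{|S|-r}{t}\Big)^r\binom tr\ge 2^{-r}(1+\eps)^r\binom tr .
\]
By~\eqref{eq:harmonic} there are at most $9(r+1)(1+\eps)^{-r}M$ such facets. For large $D$ this is less than $M/D^2$.

Part (2) holds because each facet lies in at most two balanced pockets.

For part (3), consider the graph on the $q$ quiet pockets of $L$ in which two pockets are joined if they share a facet. Let $\Delta$ be its average degree. Given a path $W,W',W''$ in it, let $G=W\cap W'$ and $G'=W'\cap W''$. No facet is in three large pockets, so $G'\not\subseteq W$. Hence $G\cap G'$ is a boundary ridge of $W$, and its outer facet $G'$ lies in two balanced pockets. For given $W$, this ridge determines the path. So fewer than $\delta t^2$ such paths start at each $W$. By convexity $\Delta(\Delta-1)\le\delta t^2$, which gives $\Delta\le\sqrt\delta\,t+1$. Counting the facets in quiet pockets,
\[
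|L|\ \ge\ q\big((\tfrac12-\eps)t+1\big)-\tfrac12q\Delta\ \ge\ q(\tfrac12-\sqrt\delta)t .
\]

For part (4) we distinguish two kinds of misleading pockets.

Suppose first that $W$ has fewer than $\delta t/2$ heavy rows. Then there are at least $\delta t^2/2$ entries $(a,b)$, in rows that are not heavy, whose outer facet $G'$ is double. Let $G=W-a$. The number of facets in the pocket $G\cup G'$ is one more than the multiplicity of $u(a,b)$ in its row, so this pocket is not large. A double facet $G'$ has at most $2\eps t+2\le3\eps t$ neighbors $G$ outside of its two large pockets, and each $G$ lies in at most two balanced pockets $W$. Hence the number of pockets of this kind is at most $6\eps tM/(\delta t^2/2)=12\delta^3M/t$.

Otherwise, we can choose $h=\lceil\delta t/2\rceil$ heavy rows and $h$ heavy columns. In the resulting submatrix, at most $6\eps th$ entries differ from the dominant value of their row or of their column. Some column has at most $6\eps t\le\delta t/4$ of those entries. Therefore there is a set $S_0$ of at least $\delta t/4$ heavy rows with the same dominant value $v$.

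Fix $a\in S_0$ and let $G=W-a$. The set $Z=(S_0-a)\cup T\subseteq G$ has at least $(\frac12+\frac\delta8)t$ elements. Let $r=\lfloor\delta^{-3/2}\rfloor$, let $R$ be a random $r$-subset of $Z$, and put $A=(R\cap S_0)+a$ and $B=R\cap T$. The expected number of entries different from $v$ in $A\times B$ is at most
\[
3\eps t\,\frac r{|Z|}+|Z|\cdot3\eps t\,\frac{r(r-1)}{|Z|(|Z|-1)}\ \le\ 6\eps r^2\ \le\ \frac12 .
\]
When there are none, the link of $G\sm R$ contains the sphere $\partial A*\partial(B+v)$, and hence equals it. Then $\deg(G\sm R)=|A|(|B|+1)\le(r+1)^2$. So $G$ contributes at least $\binom{|Z|}{r}/(2(r+1)^2)$ to~\eqref{eq:harmonic}. For large $t$ it follows that the number of facets $G$ arising in this way is at most
\[
20(r+1)^2(1+\delta/4)^{-r}M,
\]
which is less than $\eps M$ if $\delta$ is small. Each pocket of the second kind contains at least $\delta t/4$ of them, and each of them lies in at most two such pockets. Hence there are at most $8\delta^3M/t$ pockets of the second kind.
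\end{proof}

\subsection{Holes}

Choose a linear order on $[n]$. The \emph{stem} of a facet of $K$ is the set of its lowest $D-t$ vertices. Let $\sigma$ be a face with $D-t$ vertices, let $L=\lk\sigma$, and let $U$ be the set of vertices higher than all those in $\sigma$. Let $Y$ be the set of facets of $L$ contained in $U$. These correspond to the facets of $K$ with stem $\sigma$. Every other facet of $K$ containing $\sigma$ has a stem whose maximum is lower than that of $\sigma$.

A \emph{hole} is a connected component of $Y$ under adjacency. A ridge of $L$ is \emph{open} if exactly one of its two facets is in $Y$, and it \emph{belongs} to the hole containing that facet. A hole with $t$ vertices is a single facet. A hole with $t+1$ vertices consists of all the facets in a pocket, and its open ridges are the boundary ridges of the pocket.

\begin{definition}
A hole is \emph{exceptional} if one of the following happens:
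\begin{enumerate}
\item It has at least $t+2$ vertices.
\item It is an oversized pocket.
\item Some $t$-set contains three open ridges of which at least one, but not all, belong to it.
\end{enumerate}
We denote by $X$ the set of facets of $K$ that come from exceptional holes, for all $\sigma$.
\end{definition}

If the order is uniformly random, a given set of $m$ vertices of $L$ lies in $U$ with probability $p_m=1/\binom{D-t+m}{m}$. Observe that
\begin{equation}\label{eq:p}
\binom Dtp_t=1,\qquad \binom Dtp_{t+1}=\frac{t+1}{D+1},\qquad \binom Dtp_{t+2}=O\Big(\frac{t^2}{D^2}\Big).
\end{equation}

\begin{lemma}\label{l:exceptional}
For a random order, the expected size of $X$ is $O(t^6F/D^2)$.
\end{lemma}

\begin{proof}
Let $G$ be a facet in a hole of the first type. The hole contains a neighbor $G_1$ of $G$, a facet $G_2\subseteq G\cup G_1$, and a neighbor $G_3$ of $G_2$ not contained in $G\cup G_1$. Given $G$ there are $O(t^3)$ choices for these facets, and they have $t+2$ vertices, all in $U$. So the first type contributes $O(t^3)Mp_{t+2}$.

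The second type contributes at most $Mp_t/D^2$, by Lemma~\ref{l:pockets}(1).

For the third type, consider three ridges $G-a$, $G-b$, $G-c$ of $L$ in a common $t$-set $G$. Then $abc$ is a $3$-cycle in the graph of the $2$-sphere $\lk_L(G-a-b-c)$. Planar graphs are $5$-degenerate, so the number of $3$-cycles in a $2$-sphere is at most ten times its number of vertices, and so at most ten times its number of triangles. Hence $L$ has at most $10\binom t3|L|$ such triples of ridges.

Suppose that the three ridges are open and do not all belong to the same hole. Then $G\notin Y$, so their facets in $Y$ are $G-a+a'$, $G-b+b'$ and $G-c+c'$, with $a',b',c'\notin G$. There are at most eight choices for $(a',b',c')$. These vertices are not all equal, since otherwise the three facets would be adjacent. So again $t+2$ given vertices lie in $U$. The triple involves at most three holes, and each of them has at most $t+1$ facets unless it is of the first type. So the third type adds $O(t^4)Mp_{t+2}$. The statement follows from~\eqref{eq:p}.
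\end{proof}

\subsection{Filling the holes}

We now describe a randomized procedure which, given a family $H\in\mathcal H$ and an order on $[n]$, tries to output a sphere. We describe it under the assumption that all its choices so far agree with $K$, and that $H$ contains the facets of $K$. If some instruction cannot be carried out, the procedure stops.

\begin{construction}\label{cons:decode}
First guess $X$, by including each member of $H$ independently with probability $2^{-b}D^{-2}$, for the $b$ of Theorem~\ref{t:candidates}. Then go through the $(D-t)$-subsets $\sigma\subseteq[n]$ in increasing order of their maxima. When $\sigma$ is reached we know every facet of $L=\lk\sigma$, except for those in non-exceptional holes. So we know the open ridges of these holes, which are the ridges lying in exactly one known facet. (If $\sigma$ is not a face there are none, and nothing is done.) In the next three steps only these open ridges are considered.
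\begin{enumerate}
\item Every $t$-set containing more than $(\frac12+\eps)t$ open ridges is declared a facet, and its ridges are discarded.
\item The remaining ridges are split into classes, by putting together any three that lie in a common $t$-set. Each class is the set of boundary ridges of a balanced pocket $W$. It determines $W$ and the unordered pair $\{S,T\}$.
\item For each such $W$, count the boundary ridges whose outer facet lies in two $(t+1)$-sets, each containing at least $(\frac12-\eps)t$ facets not in $Y$. If there are fewer than $\delta t^2$ of them, decide which side is $S$ by a fair coin. Otherwise, with probability $1-\delta$ take as $S$ the side that indexes more heavy rows or columns of $u$, and with probability $\delta$ take the other. Ties are broken arbitrarily.
\end{enumerate}
\end{construction}

Let us check steps (1) and (2). Suppose that a $t$-set $G$ contains three or more of the open ridges. They all belong to one hole, since the holes are not exceptional. If that hole is a single facet, it is $G$. If it is a pocket $W$, then $G=W-c$ for some $c$. For $c\in S$ the set $G$ is a facet with $|T|$ open ridges, and for $c\in T$ it is a non-facet with $|S|\le(\frac12+\eps)t$ open ridges. So step (1) finds only true facets, and it fills exactly the holes that are not balanced pockets. In a balanced pocket each row and each column gives at least three ridges in a common $t$-set, so the classes in step (2) are as claimed. The outer facets are not in $Y$, so $u$ is known up to transposition.

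In step (3), every outer facet that is counted is double. Conversely, an outer facet lying in two balanced pockets is counted. Indeed, these pockets are not contained in $U$, so each has at most one facet in $Y$. Therefore:
\begin{itemize}
\item The fair coin is used only for quiet pockets.
\item When the biased coin is used it favors the correct side, unless the pocket is misleading.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $n_{\rm bal}$, $n_{\rm qui}$ and $n_{\rm mis}$ be the numbers of pairs $(\sigma,W)$ in which $W\subseteq U$ is a balanced, quiet or misleading pocket of $\lk\sigma$. Construction~\ref{cons:decode} outputs $K$ with probability at least $2^{-\Lambda}$, where
\[
\Lambda=(b+2\log D)|X|+\frac{2F}{D^2}+n_{\rm qui}+2\delta\,n_{\rm bal}+\log(1/\delta)\,n_{\rm mis}.
\]
By Lemmas~\ref{l:pockets} and~\ref{l:exceptional} and by~\eqref{eq:p}, the expected value of $\Lambda$ for a random order is at most
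\[
\Lambda_0=O\Big(\frac{t^7F}{D^2}\Big)+\frac{t+1}{t(D+1)}\Big(\frac{N}{\frac12-\sqrt\delta}+10\delta F+20\delta^3\log(1/\delta)F\Big).
\]
So for every $K$ there are an $H\in\mathcal H$ and an order for which $K$ is output with probability at least $2^{-\Lambda_0}$. For a given $H$ and a given order, at most $2^{\Lambda_0}$ spheres can have this property. Hence the number of spheres is at most $|\mathcal H|\,n!\,2^{\Lambda_0}$.

Since $F\ge h_4^*=\binom{n-D+3}{4}=\Omega(n^4)$, we have
\begin{equation}\label{eq:factorial}
\log n!=o(F/d).
\end{equation}
Taking $\delta$ small in terms of $\eta$ and then $d$ large, Theorem~\ref{t:candidates}(3) gives the result.
\end{proof}

\section{Many even-dimensional spheres}\label{sec:even}

Both of our constructions sort the facets of a cyclic polytope by the sum of their vertices, an idea that we take from~\cite{NSW}. In even dimension the flips can all be seen in a single convex polytope.

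\begin{theorem}\label{thm:even}
Let $k\ge2$ and $n\ge 2k+2$, and let $m$ be the even number in $\{n-1,n\}$. There are at least $2^{\frac2m\binom{m-k}{k}}$ neighborly geodesic $(2k-2)$-spheres with vertex set $[n]$.
\end{theorem}

\begin{proof}
Consider the angles $2\pi i/m$ for $i\in[m]$, together with the angle $\pi/m$ if $n$ is odd. There are $\binom{m-k}{k}$ ways to choose $k$ disjoint pairs $\{x_j,x_j+1\}$ in $[m]$. For each choice $x$ put $\psi_j=(2x_j+1)\pi/m$ and
\[
P_x(\theta)=\prod_{j=1}^k\big(\cos(\pi/m)-\cos(\theta-\psi_j)\big).
\]
The function $P_x$ vanishes at the $2k$ angles indexed by the pairs, and is positive at the rest of our $n$ angles. It is a trigonometric polynomial of degree $k$, whose top term is a multiple of $\cos(k\theta-\sum_j\psi_j)$.

At least $\frac2m\binom{m-k}{k}$ of the choices have the same value of $\sum_j x_j$ modulo $m/2$, and hence the same value $\alpha$ of $\sum_j\psi_j$ modulo $\pi$. Let $P\subset\R^{2k-1}$ be the convex hull of the $n$ points $(\gamma(\theta),\cos(k\theta-\alpha))$. It is full-dimensional because $n>2k$. For each of these choices $P_x$ is an affine function on $P$, and defines a facet of $P$ with $2k$ vertices. This facet projects isomorphically onto a circuit on $\gamma$, so it has two triangulations.

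Any $2k-1$ of the points are affinely independent, so all ridges of $P$ are simplices and the facets can be triangulated independently. Coning from an interior point of $P$ turns each resulting sphere into a complete simplicial fan. Finally, any $k-1$ of the points, with angles $\beta_1,\dots,\beta_{k-1}$, form the face of $P$ defined by $\prod_j(1-\cos(\theta-\beta_j))$. So the spheres are neighborly.
\end{proof}

\section{Many odd-dimensional spheres}\label{sec:odd}

In~\cite{NSW} odd spheres are obtained by removing slabs of facets, each made of $k+2$ consecutive levels, and coning the boundary of each slab to a new vertex. No face contains two of the new vertices, and this keeps the number of facets well below $F$. Here we cone each slab to a vertex that is already present. The vertex used travels around the circle, at the speed needed for no face to be created twice.

\begin{theorem}\label{thm:odd}
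Let $k\ge2$ and $n\ge2k+3$. There are at least $2^{\frac1{k+1}\binom{n-k-3}{k}}$ {\rm PL} spheres of dimension $2k-1$ with vertex set $[n]$.
\end{theorem}

\subsection{Spheres from sequences of flips}

Let $m=n-2>2k$ and let $Q\subset\R^{2k-2}$ be the cyclic polytope with vertices $\gamma(2\pi i/m)$, which we label by $i\in\Z_m$. Its facets are the unions of $k-1$ disjoint pairs $\{i,i+1\}$. Call a subset of $\Z_m$ \emph{independent} if it has no two consecutive elements. A simplex with no independent $k$-subset is covered by $k-1$ pairs of consecutive elements, and so it lies in $\partial Q$.

\begin{lemma}\label{l:stack}
Consider a sequence of flips starting at a triangulation $T_0$ of $Q$, in which no $k$-set is destroyed and later created. Then there is a {\rm PL} $(2k-1)$-sphere on $\Z_m$ and two more vertices, whose facets contained in $\Z_m$ are the vertex sets of the flips.
\end{lemma}

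\begin{proof}
Start with a cone over $T_0$, and for each flip add its vertex set $G$ as a new simplex. The set $y'$ created by the flip has not been a face before. So $G$ meets the previous complex exactly in the $k$ ridges $G-v$, $v\in y'$. By induction, we always have a PL ball with the current triangulation in its boundary. At the end, cone the boundary to a second vertex.
\end{proof}

Our triangulations come from order ideals, in a cyclic version of Kalai's squeezed balls~\cite{Kalai}. Closely related triangulations appear in~\cite{OT,Williams}. Consider the set
\[
\mathcal P=\{x\in\Z^k:\ x_j+2\le x_{j+1}\text{ for }j=1,\dots,k\},\qquad\text{where }x_{j+k}:=x_j+m,
\]
ordered coordinatewise. Let $G(x)\subset\Z_m$ be the union of the $k$ pairs $\{x_j,x_j+1\}$.

Given $x$ and $j$, let $l\ge j$ be the first index with $x_{l+1}>x_l+2$, and let $x'$ be obtained by adding one to each of $x_j,\dots,x_l$. We call $(x,x')$ a \emph{step}, with \emph{block} $j,\dots,l$ and \emph{ridge} $G(x)\cap G(x')=G(x)-x_j$. There are $k$ steps starting at $x$, with ridges $G(x)-x_j$, and $k$ steps ending at $x$, with ridges $G(x)-(x_j+1)$.

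By an \emph{ideal} we mean a lower set of $\mathcal P$ containing all elements with sufficiently small sum and none with sufficiently large sum. Two ideals differ in finitely many elements. Let $T(I)$ be the collection of ridges of the steps $(x,x')$ with $x\in I$ and $x'\notin I$.

\begin{lemma}\label{l:ideal}
For every ideal $I$, $T(I)$ is a triangulation of $Q$. Adding to $I$ a minimal element $x$ of its complement is a flip on $G(x)$, which destroys $\{x_1,\dots,x_k\}$ and creates $\{x_1+1,\dots,x_k+1\}$.
\end{lemma}

\begin{proof}
Adding $x$ exchanges the steps that end at $x$ for those that start at $x$. This is the stated flip, so one collection is a triangulation if the other is. It thus suffices to check one ideal. For $I=\{x:x_1<0\}$ the ridges are the unions of $\{0\}$ with $k-1$ disjoint pairs avoiding $0$, each obtained once. This is the cone from the vertex $0$ over the facets of $Q$ not containing it.
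\end{proof}

The next lemma replaces the coning of a slab. The lexicographic order in its proof is Rambau's~\cite{Rambau}.

\begin{lemma}\label{l:pull}
Let $T^-$ and $T^+$ be triangulations of $Q$, and let $R^\pm$ be the set of maximal simplices of $T^\pm$ that are not in $T^\mp$. Let $z$ be a vertex that belongs to every independent $k$-set lying both in a simplex of $R^-$ and in a simplex of $R^+$. Then we can go from $T^-$ to $T^+$ by:
\begin{enumerate}
\item flips on the sets $\rho+z$ with $z\notin\rho\in R^-$, each creating a set that contains $z$; followed by
\item flips on the sets $\rho+z$ with $z\notin\rho\in R^+$, each destroying a set that contains $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The families $R^-$ and $R^+$ cover the same region $\Omega$. A boundary facet of $\Omega$ not in $\partial Q$ lies in a simplex of each family and has an independent $k$-subset, so it contains $z$. Hence a generic ray from $z$ does not cross $\partial\Omega$ in the interior of $Q$, and $\Omega$ is star-convex from $z$.

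Order $\Z_m-z$ linearly, starting after $z$. A simplex $\rho=\{r_1<\dots<r_{2k-1}\}$ not containing $z$ has \emph{front} facets $\rho-r_{2j}$, which are the ones visible from $z$, and \emph{back} facets $\rho-r_{2j-1}$. Associate to $\rho$ the word indexed by $\Z_m-z$ which has a $1$ at the elements of $\rho$, and elsewhere has a $0$ or a $2$ according to whether the number of smaller elements of $\rho$ is even or odd. Suppose that $\tau$ is a back facet of $\tau+a$ and a front facet of $\tau+b$. The two words first differ at $\min(a,b)$, and there the word of $\tau+a$ has the larger letter.

Go through the simplices $\rho\in R^-$ not containing $z$, in decreasing lexicographic order of their words. Let $\tau$ be a front facet of $\rho$. By star-convexity, the other simplex of $T^-$ containing $\tau$ is in $R^-$. Either it is $\tau+z$, or it has already been treated, and this produced $\tau+z$. So we can flip on $\rho+z$, replacing $\rho$ and the cones over its front facets with the cones over its back facets.

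At the end all maximal simplices in $\Omega$ contain $z$, so they are the cones over the facets of $Q$ that lie in $\Omega$ and avoid $z$. Starting from $T^+$ gives the same triangulation, and we take that second sequence in reverse.
\end{proof}

\subsection{A travelling cone point}

\begin{construction}\label{cons:odd}
Let $w=k+2$ and fix an integer $c$. The \emph{level} of $x\in\mathcal P$ is $\ell(x)=\sum_j x_j-c$, and its \emph{stage} is $i(x)=\lfloor\ell(x)/w\rfloor$. Say that $x$ is \emph{in window $i$} if $-i\le x_1$ and $x_k+1\le m-i$. Both ends of this window represent the vertex $z_i:=-i\in\Z_m$. Let $A_i$ be the set of elements of stage $i$ in window $i$. The sets
\[
I^{\rm lo}=\{x: x_1+i(x)<0\}\ \subseteq\ I^{\rm hi}=\{x: x_k+1+i(x)\le m\}
\]
are ideals, and their difference is the union of the $A_i$. Hence so are the sets $I_i=I^{\rm lo}\cup\{x\in I^{\rm hi}: i(x)<i\}$, and $I_{i+1}\sm I_i=A_i$.

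Call $x\in A_i$ \emph{optional} if $z_i\notin G(x)$ and its level is the lowest one, $wi$, or the highest one, $wi+k+1$. Select an arbitrary set of optional elements. Let $I_i^-$ be $I_i$ together with the selected elements of level $wi$, and let $I_i^+$ be $I_{i+1}$ without the selected elements of level $wi+k+1$. These are ideals. In \emph{stage $i$} we go:
\begin{enumerate}
\item from $T(I_i)$ to $T(I_i^-)$, by the flips of Lemma~\ref{l:ideal};
\item from $T(I_i^-)$ to $T(I_i^+)$, by the flips of Lemma~\ref{l:pull} with $z=z_i$;
\item from $T(I_i^+)$ to $T(I_{i+1})$, by the flips of Lemma~\ref{l:ideal}.
\end{enumerate}
Only finitely many stages are non-empty.
\end{construction}

For a $k$-set $y\subset\Z_m$, let $\lambda_i(y)$ be the sum of its representatives in $(-i,m-i]$, minus $c+wi$. Then
\[
\lambda_{i+1}(y)=
\begin{cases}
\lambda_i(y)-w&\text{if }z_i\notin y,\\
\lambda_i(y)-w-m&\text{if }z_i\in y.
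\end{cases}
\]
In particular, $\lambda_i(y)$ decreases with $i$. The next lemma shows that Lemma~\ref{l:pull} does apply in part (2) of each stage.

\begin{lemma}\label{l:separate}
Let $R^\pm$ be defined from $T^\pm=T(I_i^\pm)$, and let $y$ be an independent $k$-set with $z_i\notin y$. If $y$ lies in a simplex of $R^-$ then $\lambda_i(y)\le k$. If it lies in a simplex of $R^+$ then $\lambda_i(y)\ge k+1$.
\end{lemma}

\begin{proof}
The simplex is the ridge of a step $(x,x')$. In the first case $x\in I_i^-$ and $x'\in A_i$. In the second, $x\in A_i$ and $x'\notin I_i^+$.

Each pair of $G(x)$ contains exactly one element of $y$. The first pair in the block loses its left end in the step, so its element of $y$ is its right end. By independence the same holds for every pair in the block. So all pairs keep their element of $y$ during the step. Let $\tilde y$ be the increasing vector of representatives of $y$ in $(-i,m-i)$. Since one of $x$ and $x'$ is in window $i$, we get $\tilde y-\one\le x\le x'\le\tilde y$, and both are in window $i$.

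In the first case $x$ has stage at most $i$. If it has stage $i$ then it is in $A_i\cap I_i^-$. Either way $\ell(x)\le wi$, so that $\lambda_i(y)\le \ell(x)+k-wi\le k$. In the second case we get in the same way $\ell(x')\ge wi+k+1$, so that $\lambda_i(y)\ge k+1$.
\end{proof}

\begin{lemma}\label{l:stage}
If a flip of stage $i$ destroys $y$ and creates $y'$, then
\[
\lambda_i(y')\ge k,\qquad \lambda_{i+1}(y)<k,\qquad \lambda_{i+1}(y')<k .
\]
\end{lemma}

\begin{proof}
For the flip on $G(x)$ with $x$ optional, neither set contains $z_i$. The pair $(\lambda_i(y),\lambda_i(y'))$ equals $(0,k)$ or $(k+1,2k+1)$, and the statement holds.

Any other flip is on $\rho+z_i$, where $z_i\notin\rho\subset G(x)$ and $x\in A_i$. Let $g_1<\dots<g_{2k}$ be the integers $x_j$ and $x_j+1$. Let $r_1<\dots<r_{2k-1}$ be the representatives of $\rho$ in $(-i,m-i)$, so that $g_l\le r_l\le g_{l+1}$. The two alternating sets are
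\[
y_0=\{r_1,r_3,\dots,r_{2k-1}\}\qquad\text{and}\qquad y_1=\{z_i,r_2,r_4,\dots,r_{2k-2}\}.
\]
Write $e=\ell(x)-wi\in[0,w)$. The vertex $z_i$ is represented by $m-i\ge g_{2k}$ in $\lambda_i$, and by $-i\le g_1$ in $\lambda_{i+1}$. Comparing term by term,
\[
\lambda_i(y_1)\ge e+k\ge k,\qquad \lambda_{i+1}(y_1)\le e-w<k,\qquad \lambda_{i+1}(y_0)\le e+k-w<k .
\]
Finally, $y_0$ is the created set only if $\rho\in R^+$, and then $\lambda_i(y_0)>k$ by Lemma~\ref{l:separate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
We first check the hypothesis of Lemma~\ref{l:stack}. By Lemma~\ref{l:stage}, a set destroyed in stage $i$ has $\lambda_j<k$ for all $j>i$, so it is not created in a later stage. Within stage $i$, the sets containing $z_i$ are created only in the first half of part (2), and destroyed only in its second half. For the other sets, the following table lists the events in the order in which they occur, with the values of $\lambda_i$ given by Lemmas~\ref{l:ideal} and~\ref{l:separate}.
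\[
\begin{array}{l|cc}
&\text{destroyed}&\text{created}\\ \hline
\text{part (1)}&0&k\\
\text{part (2), first half}&\le k&\text{none}\\
\text{part (2), second half}&\text{none}&\ge k+1\\
\text{part (3)}&k+1&2k+1
\end{array}
\]
So no set is destroyed and later created, and every selection gives a sphere with $n$ vertices.

Different selections give different spheres. Indeed, let $x\in A_i$ be optional, and suppose that $G(x)$ is the vertex set of a flip of stage $j$. One alternating subset of $G(x)$ has $\lambda_i\ge k$, and both have $\lambda_{i+1}<k$. By Lemma~\ref{l:stage} the first fact gives $j\ge i$ and the second gives $j\le i$. Since $z_i\notin G(x)$, the flip is not in part (2). Hence $G(x)$ is a facet if and only if $x$ was selected.

It remains to count the optional elements. The map $x\mapsto x+i(x)\one$ raises the level by $k\,i(x)$, so it takes those of stage $i$ to the levels $(2k+2)i$ and $(2k+2)i+k+1$. It is thus a bijection from the optional elements to the choices of $k$ disjoint pairs in $[m-1]$ with $\sum_j x_j\equiv c\pmod{k+1}$. For a suitable $c$ there are at least $\frac1{k+1}\binom{m-1-k}{k}$ of these.
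\end{proof}

\section{Counting all the spheres}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
By~\eqref{eq:F}, the exponent in Theorem~\ref{thm:even} is at least $\big(\frac{n-2k}{n}\big)^2\frac Fk$, for $d=2k-2$. The exponent in Theorem~\ref{thm:odd} is at least $\big(\frac{n-2k-2}{n}\big)^3\frac F{k+1}$, for $d=2k-1$. Each combinatorial type has at most $n!$ labelings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and of Corollaries~\ref{c:typical} and~\ref{c:neighborly}]
For $n\le2^{2^{d/33}}$ we have $2^{-d/32}\log n=o(1/d)$. So Theorem~\ref{t:upper} with $N=F$ gives the upper bound in Theorem~\ref{t:main}, while Theorem~\ref{t:lower} and~\eqref{eq:factorial} give the lower bound.

For a fixed $\beta<1$, Theorem~\ref{t:upper} with $N=\beta F$ shows that only $2^{(2\beta+o(1))F/d}$ spheres have at most $\beta F$ facets. This proves Corollary~\ref{c:typical}. For even $d$ the spheres that give the lower bound are neighborly and geodesic, which proves Corollary~\ref{c:neighborly}.
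\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:total}]
With $k=\lceil d/2\rceil$ we have $F_d(n)\le2\binom{n-k}{k}$, and $F_d(n)\ge\binom{n-k}{k}$ if $d$ is odd. By Stirling's formula the maximum of $\binom{n-k}{k}$ is $\Theta(\phi^n/\sqrt n)$. It is attained for $k\sim\frac{5-\sqrt5}{10}n\approx0.276\,n$, and the values with $k/n\notin[0.26,0.3]$ are exponentially smaller. Theorem~\ref{t:lower} for the best odd $d$ gives the lower bound.

For $n/2\le d\le n/1.6$, Theorem~\ref{t:upper} gives $\log s_d(n)=O(\phi^nn^{-3/2})$. For the other dimensions the trivial bound $\log s_d(n)\le nF_d(n)$ is already smaller than this. Summing over the fewer than $n$ possible dimensions finishes the proof.
\end{proof}

\end{document}
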